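# Zariski-dense Anosov deformations of a complex hyperbolic lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a cocompact lattice in $SU(2,1)$ that has discrete, faithful, Zariski-dense representations into simple Lie groups of higher rank. The targets include $SL_6(\mathbb C)$, $SO_0(4,4)$, $SU(4,4)$ and, subject to a parity condition, every classical group of large real rank. The lattice also has faithful, Zariski-dense, unbounded representations into $SL_6$ over non-archimedean local fields. This answers a question of Fisher.

## 1. Introduction

Let $\Gamma<SU(n,1)$, $n\ge2$, be a cocompact lattice. Superrigidity can fail for $\Gamma$, for instance through homomorphisms with infinite kernel. We consider whether it survives for embeddings.

1. Can $\Gamma$ be isomorphic to a discrete Zariski-dense subgroup of a simple Lie group that is not locally isomorphic to $SU(n,1)$?
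2. (Fisher [F, §3.2].) Must a faithful Zariski-dense representation of $\Gamma$ into a simple algebraic group over a non-archimedean local field be bounded?

**Previous results.** For real hyperbolic lattices, bending answers the analogue of the first question positively [JM]. For complex hyperbolic lattices the known theorems give rigidity.

- Goldman and Millson [GM] proved that $\Gamma$ is locally rigid in $SU(n+1,1)$, up to deformations in the centralizer of $SU(n,1)$.
- Kim, Klingler and Pansu [KKP] proved the same in $Sp(n,1)$, $U(2n,2)$ and $SO(4n,4)$. Klingler [Kl] gave a general criterion, and Kim and Zhang [KZ] treated further targets.
- Maximal representations into Hermitian groups are globally rigid [Co, Po, KM, CM]. Other superrigidity criteria appear in [BMSU].
- Towards the second question, Esnault and Groechenig [EG] proved that cohomologically rigid representations are integral.

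To my knowledge, no example for the first question and no counterexample for the second was known, for any $n\geq 2$.

**New results.** A representation $\rho:\Gamma\to SL_d(\mathbb C)$ is *$k$-Anosov* if the ratio of the $k$-th to the $(k+1)$-st singular value of $\rho(\gamma)$ grows at least exponentially in the word length of $\gamma$. This is an open condition [GW, BPS]. For torsion-free $\Gamma$ it implies that $\rho$ is discrete and faithful. A representation into a classical group is called *Anosov* if it is $k$-Anosov, for some $k$, in the defining complex representation. In Theorems A and B, Zariski density refers to $G$ as a real algebraic group.

**Theorem A.** *There is a torsion-free cocompact lattice $\Gamma<SU(2,1)$ with the following property. Let $G$ be $SL_6(\mathbb C)$, $SO_0(4,4)$ or $SU(4,4)$. Then the natural embedding*
$$\Gamma\subset SU(2,1)\subset SO_0(4,2)\subset G$$
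*is a limit in $\operatorname{Hom}(\Gamma,G)$ of Zariski-dense Anosov representations.*

**Theorem B.** *For all sufficiently large $N,p,q$, the same lattice has Zariski-dense Anosov representations into each of*
$$SU(p,q),\quad SO_0(2p,2q),\quad Sp(p,q),\quad Sp_{2N}(\mathbb R),\quad SO^*(2N),$$
$$SL_{2N}(\mathbb R),\quad SL_N(\mathbb H),\quad SL_N(\mathbb C),\quad SO_{2N}(\mathbb C),\quad Sp_{2N}(\mathbb C).$$
*For $SL_N(\mathbb C)$, their conjugacy classes contain families of complex dimension $N^2/32+O(N)$.*

**Theorem C.** *For every prime $\ell$ there are a finite extension $k/\mathbb Q_\ell$ and a faithful, Zariski-dense, unbounded representation $\Gamma\to SL_6(k)$.*

So the first question has a positive answer and the second a negative one. The examples are for $n=2$, and I make no claim for $n\ge3$.

**Method.** The key idea of [KKP], following [GM], is to determine the sign of the second-order obstruction $[u,u]$. A Bochner formula forces harmonic cocycles to have pure type. Pairing $[u,u]$ with the Kähler class and an element of the centralizer then gives a squared norm, and rigidity follows.

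We use the same sign computation to make different contributions cancel. In general, further obstructions would remain in $H^2(\Gamma,\mathfrak g)$. We remove them by finding a lattice $\Lambda$ and a Fuchsian group $\Delta\twoheadrightarrow\Lambda$ whose representation varieties agree near the relevant points. For $\Delta$, the obstruction computed in [KKP] is the only one.

The comparison of $\Delta$ with $\Lambda$ was suggested by Katz's middle convolution [Ka] (see [HN] for its braid-group form), but the proof below is direct. The integration argument in §4 follows the approach of Kim and Pansu for surface groups [KP].

**Conventions.** Put $\zeta=e^{\pi i/3}$ and $\omega=\zeta^2$. A *Hermitian module* is a finite-dimensional complex representation with a nondegenerate invariant Hermitian form. For such a module $F$, we write $F^+=F$, and $F^-$ for $F$ with the opposite form. The conjugate module is $\bar F\cong F^*$. A module $E$ is *big* if the complex Zariski closure of the image contains $SL(E)$.

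## 2. The lattice

Let $(m_1,m_2,m_3)=(3,4,4)$, and consider the cocompact Fuchsian group
$$\Delta=\langle x_1,x_2,x_3,c\mid c=x_1x_2x_3,\ x_s^{m_s}=c^6=1\rangle .$$
Let $\Lambda$ be the quotient of $\Delta$ in which $c^3$ is central and
$$(x_sc)^2=(cx_s)^2,\qquad [x_s,c^{-1}x_tc]=1\quad(s<t).\tag{1}$$

We use the following known uniformization. The orbifold $\mathbb P^2$, with weight $3$ on a smooth conic and weights $3,4,4$ on three tangent lines, is a compact quotient of the complex $2$-ball. This is the case $\mu=(2,2,6,7,7)/12$ of Mostow's theorem [Mo]; see also [U, Table 1].

The complement of these four curves is the space of unordered pairs of distinct points on a thrice-punctured sphere. Its fundamental group is generated by meridians $x_1,x_2,x_3$ of the lines and $\sigma$ of the conic. The relations are
$$x_1x_2x_3\sigma^2=1,\qquad (x_s\sigma)^2=(\sigma x_s)^2,\qquad [x_s,\sigma^{-1}x_t\sigma]=1\quad(s<t);$$
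see [EGO, §3.2] or [U, §4]. In the orbifold group we add $x_s^{m_s}=\sigma^3=1$, which gives $\sigma=x_1x_2x_3$.

Hence $\Lambda/\langle c^3\rangle$ is a cocompact lattice in $PU(2,1)$ with quotient space $\mathbb P^2$. The elements $x_s$ and $\sigma$ are complex reflections of angles $2\pi/m_s$ and $2\pi/3$. Their mirrors lie over the four respective curves.

### 2.1. A factorization criterion

**Lemma 1.** *Let $x_1,x_2,x_3\in GL(E)$, $y_s=x_s-1$ and $c=x_1x_2x_3$. Assume that $c-1$ is invertible and $\sum_s\operatorname{rank}y_s=\dim E$. Put $T=(c-1)^{-1}$ and $T'=(c^{-1}-1)^{-1}$. Then*
$$y_sTy_s=y_s,\qquad y_tTy_s=0=y_sT'y_t\quad(s<t).$$

*Proof.* We have $c-1=a_1+a_2+a_3$, where $a_1=y_1$, $a_2=x_1y_2$ and $a_3=x_1x_2y_3$. The operators $a_sT$ sum to $1$ and their ranks sum to $\dim E$. They are therefore complementary projections, so $y_tTa_s=\delta_{st}y_s$.

The image of $a_s-y_s$ lies in $\sum_{r<s}\operatorname{im}y_r$. Induction on $s$ now gives the identities involving $T$. For the last identity, apply the same argument to $(x_3^{-1},x_2^{-1},x_1^{-1})$, noting that $x_s^{-1}-1$ has the same kernel and image as $y_s$. ∎

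Call a finite-dimensional complex $\Delta$-module $E$ *admissible* if
$$c^2-c+1=0\ \text{ on }E,\qquad \sum_s\operatorname{rank}(x_s-1)=\dim E.$$
This depends only on the eigenvalue multiplicities of four elements of finite order. Consequently admissibility is preserved by complex conjugation, direct sums, extensions and deformations.

**Proposition 2.** *Every admissible representation factors through $\Lambda$.*

*Proof.* Here $c^3=-1$, $T=-c$ and $T'=-c^{-1}$. By Lemma 1, for $s<t$ both products of $y_s$ and $c^{-1}y_tc$ vanish. This gives the second relation in (1). Using $y_scy_s=-y_s$ and $c^2-c=-1$, we also find
$$(x_sc)^2=c^2+cy_sc-y_s=(cx_s)^2.\qquad∎$$

### 2.2. Three modules

**Proposition 3.** *There are irreducible admissible Hermitian modules with the following signatures and eigenvalues.*

| module | signature | $x_1$ | $x_2$ and $x_3$ | $c$ |
|---|---|---|---|---|
| $V$ | $(2,1)$ | $1,1,\omega$ | $1,1,i$ | $\zeta^{-1},\zeta^{-1},\zeta$ |
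| $B$ | $(3,0)$ | $1,1,\omega$ | $1,1,-i$ | $\zeta^{-1},\zeta^{-1},\zeta$ |
| $A$ | $(2,0)$ | $1,1$ | $1,-1$ | $\zeta^{-1},\zeta$ |

*The module $V$ embeds $\Lambda$ as a cocompact lattice in $U(2,1)$. The modules $V$ and $B$ are big. The module $A$ is real and has finite image.*

*Proof.* For $A$, take $x_1=1$, and let $x_2,x_3$ be reflections of the Euclidean plane whose product is a rotation through $\pi/3$.

For $V$, lift the generators $x_s,\sigma\in PU(2,1)$ to linear reflections in $U(2,1)$, with nontrivial eigenvalues $(\lambda_1,\lambda_2,\lambda_3)=(\omega,i,i)$ and $\omega$. Then $c=x_1x_2x_3=\lambda\sigma$ for a scalar $\lambda$. Taking determinants gives $\lambda^3=-1$. So $c-1$ is invertible, and Lemma 1 gives $y_tTy_s=0$ for $s<t$.

The commutator of $x_s$ and $\sigma^{-1}x_t\sigma$ is a scalar preserving the spectrum of $x_s$, so it is $1$. These are commuting reflections with distinct mirrors, so $y_t\sigma y_s=0$.

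If $T$ and $\sigma$ were linearly independent, they would span the two-dimensional algebra $\mathbb C[\sigma]$. Then $y_2y_1=y_3y_1=0$, and the lattice would preserve the line $\operatorname{im}y_1$, which is impossible. Hence $c(c-1)$ is scalar. This forces $\lambda+\lambda\omega=1$, that is, $\lambda=\zeta^{-1}$. So $V$ is admissible. It is faithful on $\Lambda$ because $c^3$ acts as $-1$, and it is big by Borel density.

To construct $B$, choose vectors $e_s$ spanning $\operatorname{im}y_s$. They form a basis, since $c-1$ is invertible. Let $f$ be a unit $\omega$-eigenvector of $\sigma$. As $T=\omega\sigma$, the identity $y_sTy_s=y_s$ reads
$$(\lambda_s-1)\,\omega\left(1+(\omega-1)\frac{|\langle e_s,f\rangle|^2}{\langle e_s,e_s\rangle}\right)=1.$$
Thus $\langle e_s,f\rangle\neq0$, and we normalize it to be $1$. This equation and $y_t\sigma y_s=0$ give
$$\langle e_1,e_1\rangle=\tfrac32,\qquad \langle e_2,e_2\rangle=\langle e_3,e_3\rangle=3-\sqrt3,\qquad \langle e_s,e_t\rangle=1-\omega\quad(s<t).$$

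So $V$ and its form are defined over $\mathbb Q(\omega,i)$. Let $B$ be the Galois conjugate under $\omega\mapsto\omega$, $i\mapsto-i$. This automorphism commutes with complex conjugation and sends $\sqrt3$ to $-\sqrt3$. The conjugate Gram matrix has leading minors
$$\tfrac32,\qquad\tfrac32(1+\sqrt3),\qquad\tfrac92+3\sqrt3,$$
so it is positive definite. Admissibility and bigness are preserved by Galois conjugation. ∎

The abelianization of $\Lambda$ is finite. **We fix a torsion-free finite-index subgroup $\Gamma$ of $[\Lambda,\Lambda]\cap\ker A$.** Through $V$, it is a cocompact lattice in $SU(2,1)$.

## 3. The sign of the obstruction

We recall standard facts about the cocompact Fuchsian group $\Delta$. In characteristic zero it satisfies two-dimensional Poincaré duality. Writing $h^j(F)=\dim H^j(\Delta,F)$, we have
$$h^1(F)-h^0(F)-h^2(F)=e(F):=2\dim F-\sum_{g\in\{x_1,x_2,x_3,c\}}\dim F^g.\tag{2}$$

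A nondegenerate invariant symmetric form $b$ on $F$ gives a symplectic form
$$\Omega(u,v)=\langle b(u\cup v),[\Delta]\rangle$$
on $H^1(\Delta,F)$. If $F$ is Hermitian, we take $b=\operatorname{Re}\langle\,,\rangle$ and put
$$\mathsf h(u)=\Omega(iu,u).$$
This is a nondegenerate Hermitian form on $H^1(\Delta,F)$. Replacing $F$ by $F^-$ or by $\bar F$ reverses its sign.

Let $W$ be $V$ or $B$. The modules $S^2W$, $\bigwedge^2W$ and $A\otimes W$ are irreducible. The dimensions of the fixed spaces in (2) are, respectively,
$$(3,3,3,2),\qquad(1,1,1,2),\qquad(4,2,2,3).$$
Hence each of these modules has one-dimensional $H^1$.

**Proposition 4.** *Let $(W,\varepsilon)$ be $(V,-)$ or $(B,+)$. Then $\mathsf h$ has the same sign on $H^1(\Delta,S^2W)$ and $H^1(\Delta,\bigwedge^2W)$, and the opposite sign on $H^1(\Delta,A^\varepsilon\otimes W)$.*

*Proof for $V$.* After conjugating, we must show that $S^2V^*$, $\bigwedge^2V^*$ and $A\otimes V^*$ all give the same sign.

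Each of these modules is a summand of $\operatorname{Hom}(E',E)$ with $E,E'$ admissible. A cocycle defines an extension of $E'$ by $E$, which is again admissible. By Proposition 2, the cocycle descends to $\Lambda$.

Let $X=\Gamma\backslash\mathbf H^2_{\mathbb C}$, with Kähler form $\Theta$. The space $H^2(\Lambda,\mathbb R)=H^2(\mathbb P^2,\mathbb R)$ is a line, and $\eta\mapsto\int_X\eta\wedge\Theta$ is a nonzero functional on it. Evaluation on $[\Delta]$ is therefore a multiple of this functional. So there is a constant $C$, the same for all three modules, such that
$$\mathsf h(u)=C\int_X\operatorname{Re}\langle i\alpha\wedge\alpha\rangle\wedge\Theta,\tag{3}$$
where $\alpha$ is the harmonic form representing $u|_\Gamma$. Since $\mathsf h$ is nondegenerate, $C\ne0$.

At a point of the ball, let $V=V_+\oplus V_-$ be the splitting into a positive plane and a negative line. By [KKP, §4.1], harmonic $S^2V^*$-valued one-forms have type $(1,0)$ and take values in $S^2V_+^*$.

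Likewise, harmonic $V^*$-valued one-forms have type $(1,0)$ and take values in $V_+^*$. To see this with the same conventions, use the Matsushima–Murakami identity [KKP, §3.2]. It says that $x\cdot\alpha(y)$ is symmetric in $x,y\in\mathfrak p\cong\mathbb C^2$. Writing $\alpha=(\alpha_+,\alpha_-)$, we have
$$x\cdot\alpha(y)=-\big(\alpha_-(y)\bar x,\ x^\top\alpha_+(y)\big).$$
Symmetry forces $\alpha_-=0$ and makes $\alpha_+$ complex linear.

In both cases, therefore,
$$\operatorname{Re}\langle i\alpha\wedge\alpha\rangle(y,iy)=2|\alpha(y)|^2\geq 0.$$
As in [KKP, §5.1], the integral in (3) is positive for $\alpha\ne0$. Over $\Gamma$, the module $A\otimes V^*$ is an orthogonal sum of two copies of $V^*$. The module $\bigwedge^2V^*$ is isometric over $\Gamma$ to $(\overline{V^*})^-$, which involves two sign reversals. So the integral is positive for all three modules.

*Proof for $B$.* Let $F$ be positive definite with no invariants. Hodge theory on an orbifold curve with fundamental group $\Delta$ gives $H^1=H^{1,0}\oplus H^{0,1}$. The form $\mathsf h$ has fixed and opposite signs on the two summands.

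By the Chevalley–Weil formula (orbifold Riemann–Roch), one summand, determined by the orientation convention, has dimension $w(F)-\dim F$. Here $w(F)$ is the sum, with multiplicity, of all $\theta\in[0,1)$ for which $e^{2\pi i\theta}$ is an eigenvalue of $x_1,x_2,x_3$ or $c^{-1}$. Proposition 3 gives:

| $F$ | $w(F)$ | $w(F)-\dim F$ |
|---|---|---|
| $S^2B$ | $\frac43+2+2+\frac53$ | $1$ |
| $\bigwedge^2B$ | $\frac23+\frac32+\frac32+\frac13$ | $1$ |
| $A\otimes B$ | $\frac23+2+2+\frac43$ | $0$ |

The assertion follows. ∎

For a Hermitian module $F$, let $(n_+,n_-)$ be the signature of $\mathsf h$, and put
$$\nu_\pm(F)=n_\pm-h^0(F).$$
These numbers are additive under orthogonal sums, and $\nu_++\nu_-=e(F)$. They are interchanged by $F\mapsto F^-$ and by $F\mapsto\bar F$.

**Lemma 5.** *The numbers $\nu_\pm(F)$ are locally constant on $\operatorname{Hom}(\Delta,U(F))$.*

*Proof.* By (2), the space of cocycles $Z^1(F)$ has dimension $e(F)+\dim F+h^0(F)$, and $e$ is locally constant. Let $F_j\to F$. After passing to a subsequence, $h^0(F_j)$ is constant and $Z^1(F_j)$ converges to a subspace of $Z^1(F)$ of codimension $d=h^0(F)-h^0(F_j)$.

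On cocycles, $\mathsf h$ is computed by evaluation on a fixed $2$-cycle, so it varies continuously. Hence $n_\pm(F_j)\ge n_\pm(F)-d$ for large $j$. That is, $\nu_\pm(F_j)\ge\nu_\pm(F)$. Since $\nu_++\nu_-$ is constant, both inequalities are equalities. ∎

## 4. A deformation criterion

Let $H$ be a real or complex linear algebraic group, possibly disconnected, with absolutely simple Lie algebra $\mathfrak g$. Let $\mathfrak g_{\mathbb C}$ be the complexification of $\mathfrak g$ in the real case, and $\mathfrak g$ itself in the complex case. Call $\rho:\Delta\to H$ *dense* if the complex Zariski closure of its image has Lie algebra $\mathfrak g_{\mathbb C}$.

Given $\rho$, put $\mathfrak z=\mathfrak g^\Delta$ and define $\Omega$ using the Killing form. For $\xi\in\mathfrak z$ and $u\in H^1(\Delta,\mathfrak g)$, put
$$Q_\xi(u)=\Omega([\xi,u],u).$$

**Proposition 6.** *Suppose that $\rho$ has infinite image and that $\mathfrak g_{\mathbb C}$ is a semisimple $\Delta$-module. Suppose that $u\in H^1(\Delta,\mathfrak g)$ satisfies:*

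- *(a) $Q_\xi(u)=0$ for every $\xi\in\mathfrak z$;*
- *(b) $[\xi,u]\neq0$ for every nonzero $\xi\in\mathfrak z$;*
- *(c) the only $\Delta$-invariant subalgebra $\mathfrak n\subset\mathfrak g_{\mathbb C}$ with $u\in H^1(\Delta,\mathfrak n)$ is $\mathfrak g_{\mathbb C}$.*

*Then $\rho$ is a limit of dense representations into $H$.*

*Proof.* **Integration.** Let $Y$ be the product of the conjugacy classes of the images of $x_1,x_2,x_3,c^{-1}$, and let $m:Y\to H$ be multiplication. Near $\rho$, the representation space is $m^{-1}(1)$. The kernel of $dm$ is $Z^1(\Delta,\mathfrak g)$. Its cokernel is the space of coinvariants $H^2(\Delta,\mathfrak g)\cong\mathfrak z^*$.

By the implicit function theorem, $m^{-1}(1)$ is locally the zero set of an analytic map $f:Z^1\to\mathfrak z^*$ with no constant or linear term. Its quadratic term is the obstruction to extending a first-order deformation to second order, namely $\frac12[v\cup v]$. Up to a nonzero constant, this is $Q(v):\xi\mapsto Q_\xi(v)$.

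The derivative of $Q_\xi$ at $u$ is $2\Omega([\xi,u],\cdot)$. By (b) and the nondegeneracy of $\Omega$, the map $dQ_u$ is onto. By (a) and the implicit function theorem, the analytic equation $t^{-2}f(tv)=0$ has a solution $v(t)$ with $v(0)$ representing $u$. We obtain an analytic arc $\rho_t$ with $\rho_0=\rho$ and tangent class $u$.

**Density.** Let $\mathcal O$ be the ring of convergent complex power series in $t$, and $K$ its fraction field. View the arc as a representation over $K$. Its image is infinite, so the Lie algebra $\mathfrak l\subset\mathfrak g_{\mathbb C}\otimes K$ of its Zariski closure is nonzero.

Let $\mathfrak s\subset\mathfrak g_{\mathbb C}$ be the reduction modulo $t$ of $\mathfrak l\cap(\mathfrak g_{\mathbb C}\otimes\mathcal O)$. It is $\Delta$-invariant, and $\dim\mathfrak s=\dim_K\mathfrak l$. Let $\mathfrak n$ be its normalizer.

Choose lifts $Z_t=Z+t\phi(Z)+O(t^2)\in\mathfrak l$, linear in $Z\in\mathfrak s$. Reducing $t^{-1}\big(\operatorname{Ad}\rho_t(\gamma)Z_t-(\gamma Z)_t\big)$ modulo $t$ gives
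$$[u(\gamma),\gamma Z]+\gamma\phi(Z)-\phi(\gamma Z)\in\mathfrak s.$$
So $u$ maps to zero in $H^1(\Delta,\operatorname{Hom}(\mathfrak s,\mathfrak g_{\mathbb C}/\mathfrak s))$. This coefficient module is semisimple and contains $\mathfrak g_{\mathbb C}/\mathfrak n$. Hence $u\in H^1(\Delta,\mathfrak n)$. By (c), $\mathfrak s$ is a nonzero ideal, and so $\mathfrak l=\mathfrak g_{\mathbb C}\otimes K$.

By Burnside's theorem, finitely many operators $\operatorname{Ad}\rho_t(\gamma)$ span $\operatorname{End}(\mathfrak g_{\mathbb C})\otimes K$. Thus $\operatorname{Ad}\rho_t$ is irreducible for every small $t\ne0$.

Some $\rho(\gamma)$ has infinite order, by Schur's theorem. Then $\rho_t(\gamma)$ has infinite order for all but countably many $t$. For such small $t\neq0$, the Lie algebra of the Zariski closure is a nonzero invariant subspace, so it equals $\mathfrak g_{\mathbb C}$. ∎

To verify (c) we use the following observation. If an irreducible module $S$ occurs exactly once in $\mathfrak g_{\mathbb C}$, and $u$ has a nonzero component in $H^1(\Delta,S)$, then $\mathfrak n\supset S$.

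Determinants of representations of $\Delta$ are twelfth roots of unity. For $G=SL_N(\mathbb C)$ or $SU(p,q)$, we therefore work in the finite extension $H$ defined by $\det^{12}=1$. For orthogonal $G$ we work in the full orthogonal group. In §§5–6, a representation of $\Delta$ "in $G$" means a representation into this group $H$. In all cases $H/G$ is abelian.

## 5. The small groups

**Proposition 7.** *The following representations of $\Delta$ are limits of dense representations:*

1. *$V\oplus\bar V$, in $SL_6(\mathbb C)$;*
2. *$P_0=V\oplus\bar V\oplus A^-$ in $SU(4,4)$, and $M_0=B\oplus\bar B\oplus A$ in $SU(8)$;*
3. *the real form of $P_0$, in $SO_0(4,4)$.*

*Proof.* (1) Here $\mathfrak z$ is spanned by the block matrix $\xi=\operatorname{diag}(1,-1)$. The off-diagonal blocks of $\mathfrak g$ are $S^2V\oplus\bigwedge^2V$ and its dual. Take
$$u=\alpha_1+\alpha_2+\beta_1+\beta_2,$$
with $\alpha_1\in H^1(S^2V)$, $\alpha_2\in H^1(\bigwedge^2V)$, and $\beta_1,\beta_2$ in the dual lines. Then
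$$Q_\xi(u)=4\Omega(\alpha_1,\beta_1)+4\Omega(\alpha_2,\beta_2).$$
Both pairings are perfect, so we can make this vanish with all four components nonzero. This gives (a) and (b). The four modules each occur once in $\mathfrak g$, and together they generate it. This gives (c).

(2) Write the module as $W\oplus\bar W\oplus A^\varepsilon$, with $(W,\varepsilon)$ as in Proposition 4. The off-diagonal part of the real Lie algebra $\mathfrak g$ is the sum of
$$\operatorname{Hom}(\bar W,W)=W\otimes W,\qquad \operatorname{Hom}(A^\varepsilon,W)=A^\varepsilon\otimes W,\qquad \operatorname{Hom}(\bar W,A^\varepsilon)=A^\varepsilon\otimes W,$$
each embedded by $Z\mapsto Z-Z^\dagger$, where $\dagger$ is the Hermitian adjoint. On all three, the Killing form is the same multiple of the real part of the natural Hermitian form.

Let $u=(u_1,u_2,u_3)$ accordingly. The elements of $\mathfrak z$ are the traceless block matrices $\xi=i\operatorname{diag}(a,b,d)$ with $a,b,d$ real. Up to a nonzero constant,
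$$Q_\xi(u)=(a-b)\mathsf h(u_1)+(a-d)\mathsf h(u_2)+(d-b)\mathsf h(u_3).$$
Choose $u_1$ with nonzero symmetric and alternating parts. By Proposition 4, we can then choose $u_2,u_3$ with
$$\mathsf h(u_2)=\mathsf h(u_3)=-\mathsf h(u_1)\ne0.\tag{4}$$
This gives (a) and (b).

For (c), the modules $S^2W$, $\bigwedge^2W$ and their duals each occur once in $\mathfrak g_{\mathbb C}$. The real class $u$ has a nonzero component in each. So $\mathfrak n\supset\mathfrak{sl}(W\oplus\bar W)=\mathfrak{sl}_6$.

The spaces $\operatorname{Hom}(A,W\oplus\bar W)$ and $\operatorname{Hom}(W\oplus\bar W,A)$ are isotypic components for $\mathfrak{sl}_6$. Each is irreducible under the joint action of $\mathfrak{sl}_6$ and $\Delta$. Since $\mathfrak n$ projects nontrivially to both, it contains both. Hence $\mathfrak n=\mathfrak{sl}_8$.

(3) Regard $\mathfrak{so}(4,4)$ as the subalgebra of $\mathfrak{su}(P_0)$ preserving the real structure. Its off-diagonal classes are those with $u_1\in H^1(\bigwedge^2V)$ and $u_3=-u_2$. By Proposition 4, equation (4) has a solution of this form, which gives (a) and (b). The modules $\bigwedge^2V$, $A\otimes V$ and their duals each occur once in $\mathfrak{so}_8(\mathbb C)$, and together they generate it. This gives (c). ∎

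## 6. The large groups

**Lemma 8.** *Let $E$ be a big Hermitian module with $\dim E\geq3$, on which some element has eigenvalues of different moduli. Let $F$ be an irreducible Hermitian module with a definite form. If both numbers $\nu_\pm(\operatorname{Hom}(F,E))$ are positive, then $E\oplus F$ is a limit of big Hermitian modules.*

*Proof.* The Lie algebra of the Zariski closure lies in $\mathfrak{sl}(E)\oplus\mathfrak{sl}(F)$ and surjects onto $\mathfrak{sl}(E)$. Its intersection with $\mathfrak{sl}(E)$ is an ideal. If this ideal were zero, the unbounded $\Delta$-module $\mathfrak{sl}(E)$ would be a subquotient of the bounded module $\mathfrak{sl}(F)$. So the Zariski closure contains $SL(E)\times1$.

It follows that $\operatorname{Hom}(F,E)$ and $\operatorname{Hom}(E,F)$ are irreducible and each occurs once in $\mathfrak{sl}(E\oplus F)$. Together they generate it. The centralizer $\mathfrak z$ in $\mathfrak{su}(E\oplus F)$ is a line, and $Q$ is proportional to $\mathsf h$ on $H^1(\Delta,\operatorname{Hom}(F,E))$. This form is indefinite by hypothesis. Apply Proposition 6 to a nonzero isotropic class. ∎

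Let $p,q\ge137$. Write
$$p=4+8k+3b,\qquad q=4+8k'+3b',\qquad 0\le b,b'\le7,\quad k,k'\ge14,$$
and define the admissible module of signature $(p,q)$
$$E_0=P_0\oplus M_0^{\oplus k}\oplus(M_0^-)^{\oplus k'}\oplus B^{\oplus b}\oplus(B^-)^{\oplus b'}.$$
Put $N=p+q$.

**Proposition 9.** *The module $E_0$ is a limit of big Hermitian modules.*

*Proof.* On both $P_0$ and $M_0$, the eigenvalue multiplicities are $(6,1,1)$ for $x_1$, $(5,1,1,1)$ for $x_2$ and $x_3$, and $(4,4)$ for $c$. The eigenvalues themselves also agree. For $D=P_0$ or $M_0$, formula (2) gives
$$e(\operatorname{Hom}(M_0,D))=128-38-28-28-32=2,$$
$$e(\operatorname{Hom}(B,D))=48-13-11-11-12=1.$$
Since $P_0$ and $M_0$ are isometric to their conjugates,
$$\nu_\pm(\operatorname{Hom}(M_0,D))=1.\tag{5}$$

By Proposition 7, there are big modules $P,M$ arbitrarily near $P_0,M_0$. They receive no nonzero homomorphism from $B$. By Lemma 5, the pair $(\nu_+,\nu_-)$ for $\operatorname{Hom}(B,D)$ is therefore $(1,0)$ or $(0,1)$. Also $e(\operatorname{End}B)=-2$, so $\nu_\pm(\operatorname{End}B)=-1$.

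Start with $P$. Add the copies of $M^\pm$ one at a time, and then the copies of $B^\pm$. After each addition, use Lemma 8 to make the sum big by an arbitrarily small deformation. The eigenvalue hypothesis holds because we stay near a module containing $V$. By Lemma 5, the positivity hypothesis can be checked on the undeformed direct sum.

When we add $M^\pm$, positivity follows from (5). When we add $B^\pm$, each pair $M_0\oplus M_0^-$ contributes $1$ to both numbers $\nu_\pm$. The other eight-dimensional summands contribute nonnegative amounts. Each of the at most $13$ earlier copies of $B^\pm$ contributes $-1$. So both numbers are at least $\min(k,k')-13\geq1$. ∎

Put $r=k+k'$, so that $N=8r+O(1)$. Each of $S^2E_0$ and $\bigwedge^2E_0$ is an orthogonal sum of $\binom r2$ modules $M_0^\pm\otimes M_0^\pm$ and $O(r)$ modules from a fixed finite list. A similar count applies to $\operatorname{End}E_0$. By (5) and Lemma 5, every Hermitian $E$ near $E_0$ satisfies
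$$\nu_\pm(S^2E),\ \nu_\pm({\textstyle\bigwedge^2}E)=\frac{r^2}2+O(r),\qquad e(\mathfrak{sl}(E))=2r^2+O(r).\tag{6}$$
From now on, $N$ is so large that all these numbers are positive.

**Proposition 10.** *For each group $G$ in Theorem B, the representation defined by $E_0$ and the natural embedding of $SU(p,q)$ or $U(p,q)$ in $G$ is a limit of dense representations.*

*Proof.* Proposition 9 covers $SU(p,q)$. Let $E$ be a big Hermitian module arbitrarily near $E_0$.

Each of $SO_0(2p,2q)$, $SO^*(2N)$, $Sp(p,q)$ and $Sp_{2N}(\mathbb R)$ contains $U(p,q)$, with
$$\mathfrak g=\mathfrak u(p,q)\oplus\mathfrak m.$$
Here $\mathfrak m=\bigwedge^2E$ for the first two groups and $\mathfrak m=S^2E$ for the last two. The Killing form on $\mathfrak m$ is a nonzero multiple of the real part of its Hermitian form. The centralizer $\mathfrak z$ is the centre of $\mathfrak u(p,q)$, which acts on $\mathfrak m$ by imaginary scalars.

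So $Q$ is proportional to $\mathsf h$ on $H^1(\Delta,\mathfrak m)$. By (6), there is a nonzero isotropic class. The two irreducible summands of $\mathfrak m_{\mathbb C}$ each occur once in $\mathfrak g_{\mathbb C}$, and together they generate it. Proposition 6 applies.

Next take the resulting dense representations and use the inclusions
$$Sp_{2N}(\mathbb R)\subset SL_{2N}(\mathbb R),\qquad Sp(p,q)\subset SL_N(\mathbb H).$$
Now $\mathfrak z=0$. The complement $\mathfrak m'$ of the smaller Lie algebra is absolutely irreducible, since its complexification is the primitive part of $\bigwedge^2\mathbb C^{2N}$. As $e$ is locally constant,
$$e(\mathfrak m')=2e({\textstyle\bigwedge^2}E)+e(\mathfrak{sl}(E))>0.$$
Any nonzero class in $H^1(\Delta,\mathfrak m')$ satisfies the hypotheses of Proposition 6.

Finally, each of the three complex groups has a real form already treated. A dense representation in that real form is dense in the complex group, in the sense of §4. ∎

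## 7. Proofs of the theorems

**Descent and the Anosov property.** In the defining complex representation of $G$, each limit in Propositions 7 and 10 with noncompact target is one of
$$V\oplus\bar V,\qquad P_0,\qquad E_0,\qquad E_0\oplus\bar E_0.$$
These modules are admissible, and so are all nearby modules. By Proposition 2, all nearby representations factor through $\Lambda$. They send $\Gamma\subset[\Lambda,\Lambda]$ into $G$.

Each of the four modules is a sum of $j$ copies of $V$ or $\bar V$ and a bounded module, where $j=2$ or $4$. The singular values of $\gamma\in\Gamma$ on $V$ are $e^{d},1,e^{-d}$, where $d$ is proportional to the displacement of a base point in the ball. Since $\Gamma$ is cocompact, the restriction of each module to $\Gamma$ is $j$-Anosov. By openness, so are all nearby representations.

Passing to a finite-index subgroup does not change the Lie algebra of a Zariski closure. Since $A|_\Gamma$ is trivial, the limits in Proposition 7 restrict to the natural embeddings of Theorem A. This proves Theorems A and B for the groups that are not complex.

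**Complex groups.** Let $G$ be complex, and let $\rho:\Delta\to H$ be one of the dense representations just constructed. Then $H^2(\Delta,\mathfrak g)=0$, so $\operatorname{Hom}(\Delta,H)$ is a complex manifold near $\rho$. Choose a connected neighbourhood $\mathcal U$ of $\rho$ consisting of admissible representations that are Anosov on $\Gamma$ and have irreducible adjoint action of $\Gamma$. All of them are dense.

We have $\dim H^1(\Delta,\mathfrak g)=e(\mathfrak g)>0$. For $SL_6(\mathbb C)$, formula (2) gives $e(\mathfrak g)=2$. In the other cases positivity follows from (6). Moreover, the restriction map
$$H^1(\Delta,\mathfrak g)=H^1(\Lambda,\mathfrak g)\longrightarrow H^1(\Gamma,\mathfrak g)\tag{7}$$
is injective, because $\Gamma$ has finite index in $\Lambda$.

For some $\gamma\in\Gamma$, the function
$$f(\rho')=\operatorname{tr}\operatorname{Ad}\rho'(\gamma)$$
is nonconstant on $\mathcal U$. Otherwise the irreducible representations $\operatorname{Ad}\rho'|_\Gamma$ would all be conjugate. Every tangent class would then vanish in $H^1(\Gamma,\operatorname{End}\mathfrak g)$. This contradicts (7), since $\mathfrak g$ is a direct summand of $\operatorname{End}\mathfrak g$.

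By the open mapping theorem, there are $\rho'$ arbitrarily near $\rho$ with $f(\rho')\notin\mathbb R$. The Lie algebra of the real Zariski closure of $\rho'(\Gamma)$ spans $\mathfrak g$ over $\mathbb C$. It is therefore either $\mathfrak g$ or a real form of $\mathfrak g$. A real form would make all adjoint traces real. So $\rho'(\Gamma)$ is Zariski dense over $\mathbb R$.

For $SL_N(\mathbb C)$, (6) and (7) show that these representations give families of conjugacy classes of dimension
$$e(\mathfrak{sl}(E))=N^2/32+O(N).$$
This completes the proofs of Theorems A and B. ∎

**Proof of Theorem C.** Take $G=SL_6(\mathbb C)$, with $\mathcal U$, $\gamma$ and $f$ as above. The affine variety $\operatorname{Hom}(\Delta,H)$ and the function $f$ are defined over $\mathbb Q$. The set $f(\mathcal U)$ is open in $\mathbb C$, so it contains a number
$$a=\frac{1+\ell z}{\ell^{\,j}},\qquad z\in\mathbb Z[i],\quad j\ge1.$$
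This number is non-integral at every place above $\ell$.

The fibre $f^{-1}(a)$ is defined over $\overline{\mathbb Q}$, so its algebraic points are dense in it for the classical topology. Choose an algebraic point $\rho'\in\mathcal U\cap f^{-1}(a)$. Then $\rho'|_\Gamma$ is a faithful Zariski-dense representation into $SL_6(L)$, for some number field $L$.

Let $k$ be a completion of $L$ at a place above $\ell$. Faithfulness and Zariski density are unchanged by the extension $L\subset k$. The image in $SL_6(k)$ is unbounded, because $\operatorname{tr}\operatorname{Ad}\rho'(\gamma)=a$ is not integral. ∎
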